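\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathscr{H}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\allowdisplaybreaks

\title[Uniqueness for a mixed order Schr\"odinger equation]{Uniqueness and nondegeneracy of positive solutions\\ of a mixed order nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the positive solutions, vanishing at infinity, of
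\[ -\Delta u+(-\Delta)^su+u=u^p\quad\mbox{in }\R^n, \]
for all $n\ge1$, $s\in(0,1)$ and $p>1$. Such a solution exists if and only if $(n-2)p<n+2$. It is then unique up to translations, nondegenerate and of Morse index one, and we find its exact asymptotics at infinity. No assumption is made on the energy or on the Morse index.

Existence, uniqueness and nondegeneracy are proved for every positive superposition of operators $(-\Delta)^\sigma$ with $\sigma\in(0,1]$. In particular, every positive solution of the subcritical equation $(-\Delta)^su+u=u^p$ is a translate of the ground state, in any dimension.

The proof is based on the logarithmic convexity of solutions with respect to $|x|^2$, and on a sign property that the radial linearized operator acquires after conjugation with a Hardy operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives a complete description of the solutions of the mixed local/nonlocal Schr\"odinger equation
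\begin{equation}\label{main}
-\Delta u+(-\Delta)^su+u=u^p\quad\mbox{in }\R^n
\end{equation}
such that
\begin{equation}\label{side}
u>0\ \mbox{ in }\R^n\qquad\mbox{and}\qquad\lim_{|x|\to+\infty}u(x)=0.
\end{equation}
We call them \emph{positive solutions} (see Definition~\ref{def:sol}). Here $n\ge1$, $s\in(0,1)$, $p>1$ and
\[
(-\Delta)^su(x)=c_{n,s}\,\mathrm{P.V.}\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy,
\qquad c_{n,s}:=\frac{4^s\,s\,\Gamma(\frac n2+s)}{\pi^{n/2}\,\Gamma(1-s)},
\]
so that $(-\Delta)^s$ has symbol $|\xi|^{2s}$ when $\widehat g(\xi):=\int_{\R^n}g(x)e^{-ix\cdot\xi}\,dx$.

For the classical equation $-\Delta u+u=u^p$, uniqueness of positive solutions was proved by Kwong~\cite{Kw} by ODE methods. Less is known for the fractional equation
\begin{equation}\label{frac}
(-\Delta)^su+u=u^p\quad\mbox{in }\R^n.
\end{equation}
Frank and Lenzmann~\cite{FL} for $n=1$, and Frank, Lenzmann and Silvestre~\cite{FLS} for all $n$, proved uniqueness and nondegeneracy of \emph{ground states}, which in~\cite{FLS} are the positive solutions of Morse index one (see also~\cite{FV} for $s$ close to $1$). Whether all positive solutions are ground states was asked in~\cite{Fr}. The answers known to us concern $n=1$. They are due to Amick and Toland~\cite{AT} for $s=\frac12$ and $p=2$, to Fall and Weth~\cite{FW} for $p=2$, and to Jiang, Zeng and Zhou~\cite{JZZ} for $s\ge\frac15$ and part of the subcritical range of $p$. A sequel in higher dimensions is announced in~\cite{JZZ}.

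As for~\eqref{main}, Dipierro, Su, Valdinoci and Zhang~\cite[Theorem~1.5]{DSVZ} showed that for $n\ge2$ and subcritical $p$ there is a classical, positive, radial solution, which is comparable to $|x|^{-n-2s}$ at infinity. Su, Zhang and Zhang~\cite{SZZ1} obtained uniqueness and nondegeneracy of least energy solutions when $s$ is close to $0$ or to $1$. Recently, in~\cite{SZZ2}, they treated $n=1$, proving uniqueness and nondegeneracy among solutions of Morse index one for all $s$, and among all positive solutions for $s\ge\frac12$. The case $s<\frac12$ is left open there. For ground states of the Dirichlet problem in a ball, see~\cite{Gou}. When $n\ge2$ and $s$ is arbitrary, we are not aware of a uniqueness result for~\eqref{main}, even for least energy solutions.
\medskip

We remove all these restrictions, through the following steps:
\begin{itemize}
\item We show that every positive solution is radial, and that its logarithm is a convex function of $|x|^2$ (Propositions~\ref{prop:sym} and~\ref{prop:log}).
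\item By a comparison with tangent Gaussians, we control the term produced in the dilation identity by the lack of scale invariance (Lemma~\ref{lem:gauss}).
\item We deduce that \emph{every} positive solution is nondegenerate and has Morse index one (Proposition~\ref{prop:gap} and Corollary~\ref{cor:nondeg}).
\item As a consequence, every positive solution is an attracting fixed point of a gradient-like iteration on a connected set, and so there is only one (Proposition~\ref{prop:unique}).
\end{itemize}

Our first result strengthens~\cite[Theorem~1.5]{DSVZ} into a classification.

\begin{Theorem}[Classification of positive solutions]\label{th:main}
Let $n\ge1$, $s\in(0,1)$ and $p>1$.

Then, \eqref{main} has a positive solution if and only if $(n-2)p<n+2$. In this case, there is a classical, radial, strictly decreasing solution $Q$ such that the positive solutions of~\eqref{main} are exactly the functions $Q(\cdot-x_0)$, with $x_0\in\R^n$.

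Furthermore,
\begin{equation}\label{tail}
\lim_{|x|\to+\infty}|x|^{n+2s}Q(x)=c_{n,s}\int_{\R^n}Q^p\,dx\in(0,+\infty).
\end{equation}
\end{Theorem}

\begin{Theorem}[Nondegeneracy]\label{th:nondeg}
Let $Q$ be as in Theorem~\ref{th:main}.

Then, the operator $-\Delta+(-\Delta)^s+1-pQ^{p-1}$ on $L^2(\R^n)$ has Morse index one, and its kernel is spanned by $\partial_1Q,\dots,\partial_nQ$.
\end{Theorem}

The proofs work for a larger class of operators. Throughout the paper, $\mu$ is a nonzero, nonnegative, finite Borel measure on $(0,1]$, and $s_\star\in(0,1]$ is the largest point of its support. We consider
\begin{equation}\label{gen}
\mathcal L_\mu u+u=u^p\quad\mbox{in }\R^n,\qquad\mbox{where}\quad
\mathcal L_\mu:=\int_{(0,1]}(-\Delta)^\sigma\,d\mu(\sigma).
\end{equation}
Equation~\eqref{main} corresponds to $\mu=\delta_1+\delta_s$. Arbitrary positive coefficients in~\eqref{main} are also covered, after multiplying $u$ and the equation by suitable constants.

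\begin{Theorem}[Superpositions of fractional Laplacians]\label{th:gen}
Let $n\ge1$ and $p>1$.

Then, \eqref{gen} has a positive solution if and only if
\begin{equation}\label{sub}
(n-2s_\star)\,p<n+2s_\star.
\end{equation}
In this case:
\begin{itemize}
\item[(a)] The positive solution $u$ is unique up to translations.
\item[(b)] It belongs to $L^1(\R^n)\cap H^1(\R^n)$. After a translation, it is radial and strictly decreasing, and $\log u$ is a convex function of $|x|^2$.
\item[(c)] The operator $\mathcal L_\mu+1-pu^{p-1}$ on $L^2(\R^n)$ has Morse index one, and its kernel is spanned by $\partial_1u,\dots,\partial_nu$.
\end{itemize}
\end{Theorem}

The proof uses no earlier uniqueness theorem, and for $\mu=\delta_1$ it recovers the result of~\cite{Kw} in $\R^n$. For $\mu=\delta_s$, it answers the question in~\cite{Fr}:

\begin{Corollary}[The fractional equation]\label{cor:frac}
Let $n\ge1$, $s\in(0,1)$ and $p>1$, with $(n-2s)p<n+2s$.

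Then, up to translations, \eqref{frac} has exactly one nontrivial, nonnegative weak solution in $H^s(\R^n)$. In particular, every such solution is a ground state.
\end{Corollary}

Let us describe the main idea. A positive solution satisfies $u=\K*u^p$, where $\K$ is the Bessel kernel of $\mathcal L_\mu+1$. We need to show that the second radial eigenvalue of $v\mapsto\K*(u^{p-1}v)$ is smaller than $1/p$. For some local systems and fourth order equations, bounds of this kind were recently obtained at every positive solution in~\cite{CW,LE,MD}, by combining the dilation $x\cdot\nabla u$ with order preserving properties of the radial Green operator (see also~\cite{XZZ} for the Choquard equation). The radial Green function of $-\Delta+1$ is a product of a function of the smaller radius and a function of the larger one, and our kernel lacks this structure.

We therefore replace the derivative of a radial function $h$ by the difference $Dh$ between $h(r)$ and the mean of $h$ over $B_r$ with weight $u^p$. The map $D$ is an isometry modulo constants. In the variable $Dh$, the linearized operator, corrected by a term of rank one, has a nonpositive kernel off the diagonal (Lemma~\ref{lem:sign}). Hence it is enough to find a positive strict supersolution. We show that $D\gamma$ is one, where $\gamma:=-x\cdot\nabla u/u$. The positivity of $D\gamma$ is not known in advance. It follows from a second maximum principle, which comes from the convexity of $t\mapsto t^p$ (Lemmata~\ref{lem:hardy} and~\ref{lem:eta}). Extension problems, oscillation theory and continuation in the parameters are not needed.
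\medskip

The plan of the paper is the following. Section~\ref{sec:qual} sets up the framework and proves symmetry and logarithmic convexity. Section~\ref{sec:dil} deals with the dilation identity, and Section~\ref{sec:nondeg} with nondegeneracy. The proofs of the main results are completed in Section~\ref{sec:uniq}. The facts that we need about the Bessel kernel are proved in Appendix~\ref{app}.

\section{Qualitative properties of positive solutions}\label{sec:qual}

In this section we prove part~(b) of Theorem~\ref{th:gen}. Condition~\eqref{sub} is not assumed until Section~\ref{sec:uniq}.

\subsection{Functional framework}
We identify a radial function with its profile on $[0,+\infty)$, and we write $\|\cdot\|_q$ for the norm of $L^q(\R^n)$. The symbol of $\mathcal L_\mu+1$ is $\phi(|\xi|^2)$, where
\[ \phi(t):=1+\int_{(0,1]}t^\sigma\,d\mu(\sigma). \]
For every $\sigma\in(0,s_\star)$ there is $c_\sigma>0$ such that
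\begin{equation}\label{lower}
\phi(t)\ge c_\sigma t^\sigma\qquad\mbox{for all }t\ge0.
\end{equation}
For $\sigma\in(0,1)$ we have
\[
(-\Delta)^\sigma\varphi=\frac{\sigma}{\Gamma(1-\sigma)}\int_0^{+\infty}\frac{\varphi-e^{t\Delta}\varphi}{t^{1+\sigma}}\,dt
\quad\mbox{and}\quad
\|\varphi-e^{t\Delta}\varphi\|_1\le\min\{t\|\Delta\varphi\|_1,2\|\varphi\|_1\}.
\]
Hence the operators $(-\Delta)^\sigma:W^{2,1}(\R^n)\to L^1(\R^n)$ are bounded uniformly in $\sigma\in(0,1]$, and $\mathcal L_\mu$ is bounded between the same spaces.

\begin{Definition}[Positive solution]\label{def:sol}
A positive solution of~\eqref{gen} is a continuous function $u$ which satisfies~\eqref{side} and
\begin{equation}\label{distr}
\int_{\R^n}u\,(\mathcal L_\mu\varphi+\varphi)\,dx=\int_{\R^n}u^p\varphi\,dx\qquad\mbox{for all }\varphi\in C^\infty_c(\R^n).
\end{equation}
\end{Definition}

This includes the classical solutions of~\eqref{main}--\eqref{side}. For weak solutions of finite energy, see Lemma~\ref{lem:boot} and the comment after it.

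The next result is proved in Appendix~\ref{app}.

\begin{Theorem}[Properties of the kernels]\label{th:ker}
There exist $\K$, $\M\in L^1(\R^n)$ such that
\[
\widehat\K(\xi)=\frac1{\phi(|\xi|^2)}\qquad\mbox{and}\qquad
\widehat\M(\xi)=s_\star-\frac{|\xi|^2\phi'(|\xi|^2)}{\phi(|\xi|^2)}.
\]
Moreover:
\begin{itemize}
\item[(a)] $\K$ and $\M$ are positive superpositions of Gaussian heat kernels. In particular, they are positive, radial and strictly decreasing. Also, $\|\K\|_1=1$.
\item[(b)] For every $\rho>0$, the means of $\K(x-\cdot)$ and of $\M(x-\cdot)$ over $\partial B_\rho$ are nondecreasing functions of $|x|\in[0,\rho)$.
\item[(c)] $\K\in L^q(\R^n)$ for every $q\in[1,+\infty)$ with $n(1-\frac1q)<2s_\star$.
\item[(d)] If $\mu=\delta_1+\delta_s$, then $\K\in W^{1,1}(\R^n)$ and $|x|^{n+2s}\K(x)\to c_{n,s}$ as $|x|\to+\infty$.
\end{itemize}
\end{Theorem}

We will use three standard facts. First, the convolution of two nonnegative, radial, nonincreasing functions is radial and nonincreasing. Second, if $a$ is bounded and vanishes at infinity, then $g\mapsto a\,\K*(ag)$ is compact on $L^2(\R^n)$, since $\widehat\K$ also vanishes at infinity. The third is the Perron--Frobenius Theorem (see~\cite[Theorem~XIII.43]{RS}): if a compact, self-adjoint, positive semidefinite operator on an $L^2$ space has an a.e.\ positive kernel, then its norm is a simple eigenvalue, with a positive eigenfunction. By orthogonality, every nonnegative eigenfunction belongs to this eigenvalue.

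\begin{Lemma}\label{lem:int}
Let $u$ be a continuous function satisfying~\eqref{side}.

Then, $u$ is a positive solution of~\eqref{gen} if and only if
\begin{equation}\label{inteq}
u=\K*u^p.
\end{equation}
In this case, $u\in L^1(\R^n)\cap H^1(\R^n)$ and
\begin{equation}\label{transl}
\partial_iu=p\,\K*(u^{p-1}\partial_iu)\qquad\mbox{for }i=1,\dots,n.
\end{equation}
\end{Lemma}

\begin{proof}
By density, \eqref{distr} extends to $\varphi\in W^{2,1}(\R^n)$. The choice $\varphi:=\K*\psi$, with $\psi\in C_c^\infty(\R^n)$, gives~\eqref{inteq}. The converse follows from $\K*(\mathcal L_\mu\varphi+\varphi)=\varphi$.

Assume now~\eqref{inteq}. By~\eqref{side}, we have $u^p\le g+\frac u2$ for some bounded $g\ge0$ with compact support. Iterating, for every $N\ge1$,
\[ u\le\sum_{j=0}^{N-1}2^{-j}\,\K^{*(j+1)}*g+2^{-N}\|u\|_\infty. \]
Letting $N\to+\infty$, we find $\|u\|_1\le2\|g\|_1$. In particular, $u\in L^2(\R^n)$.

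Next, let $\delta_yu:=u(\cdot+y)-u$ and $C:=p\|u\|_\infty^{p-1}$, so that $|\delta_y(u^p)|\le C|\delta_yu|$. Choose $R$ such that $\widehat\K\le\frac1{2C}$ outside $B_R$. Splitting the frequencies at $|\xi|=R$ and using~\eqref{inteq} for the high ones, we get
\[ \|\delta_yu\|_2\le R\,|y|\,\|u\|_2+\tfrac12\|\delta_yu\|_2. \]
Hence $u\in H^1(\R^n)$, and~\eqref{transl} follows by differentiating~\eqref{inteq}.
\end{proof}

\subsection{Radial symmetry}
For~\eqref{main} and~\eqref{frac}, symmetry is known from~\cite{DSVZ} and~\cite{FQT,FLS}. We include a short proof for general $\mu$, by the method of moving planes in integral form~\cite{CLO}.

\begin{Proposition}\label{prop:sym}
Let $u$ be a positive solution of~\eqref{gen}.

Then, after a translation, $u$ is radial and strictly decreasing.
\end{Proposition}

\begin{proof}
Fix a unit vector $e$. Let $\Sigma_\lambda:=\{x\cdot e>\lambda\}$, let $x^\lambda$ be the reflection of $x$ across $\partial\Sigma_\lambda$, and set
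\[ w_\lambda(x):=u(x)-u(x^\lambda),\qquad\Omega_\lambda:=\{x\in\Sigma_\lambda: w_\lambda(x)>0\}. \]
By~\eqref{inteq}, for $x\in\Sigma_\lambda$,
\begin{equation}\label{refl}
w_\lambda(x)=\int_{\Sigma_\lambda}\big(\K(x-y)-\K(x^\lambda-y)\big)\big(u^p(y)-u^p(y^\lambda)\big)\,dy,
\end{equation}
and the first factor in the integral is positive. The set $Z:=\{pu^{p-1}\ge\frac14\}$ is compact, and~\eqref{refl} gives
\[
\sup_{\Sigma_\lambda}w_\lambda^+\le\Big(\frac14+p\|u\|_\infty^{p-1}\sup_{x\in\R^n}\int_{\Omega_\lambda\cap Z}\K(x-y)\,dy\Big)\sup_{\Sigma_\lambda}w_\lambda^+.
\]
Since $\K\in L^1(\R^n)$, there is $\epsilon>0$, independent of $\lambda$, such that
\begin{equation}\label{small}
|\Omega_\lambda\cap Z|<\epsilon\quad\mbox{implies}\quad\Omega_\lambda=\varnothing.
\end{equation}
Thus $\Omega_\lambda=\varnothing$ for large $\lambda$, while $0\in\Omega_\lambda$ for very negative $\lambda$. Therefore $\lambda_0:=\sup\{\lambda:\Omega_\lambda\ne\varnothing\}$ is finite. For $\lambda\ge\lambda_0$ we have $w_\lambda\le0$ in $\Sigma_\lambda$, and by~\eqref{refl} either $w_\lambda\equiv0$ or $w_\lambda<0$ there.

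If $w_{\lambda_0}<0$ in $\Sigma_{\lambda_0}$, then $|\Omega_\lambda\cap Z|\to0$ as $\lambda\to\lambda_0$ by dominated convergence, and~\eqref{small} contradicts the definition of $\lambda_0$. So $w_{\lambda_0}\equiv0$. For $\lambda>\lambda_0$ we must have $w_\lambda<0$ in $\Sigma_\lambda$, since otherwise $u$ would be periodic in the direction $e$.

Hence $u$ is symmetric about $\partial\Sigma_{\lambda_0}$ and strictly decreasing in the direction $e$ in $\Sigma_{\lambda_0}$. In particular, $\partial\Sigma_{\lambda_0}$ contains every maximum point of $u$. Since $e$ is arbitrary, the claim follows.
\end{proof}

From here to the end of Section~\ref{sec:nondeg}, $u$ is an arbitrary radial, strictly decreasing positive solution of~\eqref{gen}, and
\[ f:=u^p. \]

\subsection{Logarithmic convexity}
Our aim in this part is the following:

\begin{Proposition}\label{prop:log}
The function $t\mapsto\log u(\sqrt t)$ is convex on $[0,+\infty)$.
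\end{Proposition}

We first prove plain convexity, and then improve it by iterating the equation.

\begin{Lemma}\label{lem:conv}
The function $t\mapsto u(\sqrt t)$ is convex on $[0,+\infty)$.
\end{Lemma}

\begin{proof}
We have to show that $g(r):=-u'(r)/r\ge0$ is nonincreasing. Since $u\in H^1(\R^n)$, we can regard $g$ as a radial function in $L^2(\R^{n+2})$. Let $\widetilde\K$ be the kernel $\K$ of Theorem~\ref{th:ker} in dimension $n+2$. By Bochner's relation~\cite[Chapter~IV, Theorem~3.10]{SW}, a radial Fourier multiplier acts on $x_1g(|x|)$ in $\R^n$ as it acts on $g$ in $\R^{n+2}$. Thus~\eqref{transl} reads
\[ g=\widetilde\K*(a^2g)\quad\mbox{in }\R^{n+2},\qquad\mbox{where }a:=\sqrt{pu^{p-1}}. \]
So $ag$ is a nonnegative eigenfunction, with eigenvalue $1$, of the operator $B\psi:=a\,\widetilde\K*(a\psi)$. By the Perron--Frobenius Theorem, $B^j\chi_{B_1}$ converges in $L^2(\R^{n+2})$ to a positive multiple of $ag$ as $j\to+\infty$.

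Now, $B$ preserves the class of nonnegative, radial, nonincreasing functions. Hence $ag$ is in this class, and so is $g=\widetilde\K*(a\cdot ag)$.
\end{proof}

\begin{Lemma}\label{lem:power}
Let $q>1$. Let $U:[0,+\infty)\to(0,+\infty)$ be nonincreasing, with $U^{1/q}$ convex, and define $F$ by $F(|x|^2):=\big(\K*U(|\cdot|^2)\big)(x)$.

Then, $F^{1/q}$ is convex.
\end{Lemma}

\begin{proof}
Step 1. Let $c:=\frac q{q-1}$. We claim that, for all $t$, $a$, $b\ge0$,
\begin{equation}\label{four}
\begin{split}
&\big(U(t)-U(t+a)\big)\big(U(t)-U(t+b)\big)\\
&\qquad\le c\,U(t)\big(U(t)-U(t+a)-U(t+b)+U(t+a+b)\big).
\end{split}
\end{equation}
We may assume that $U(t)=1$, $U(t+a)=y^q$ and $U(t+b)=z^q$, with $y$, $z\in(0,1]$. By convexity,
\[ U^{1/q}(t+a+b)\ge y+z-1=yz-(1-y)(1-z). \]
We use the tangent line of the $q$th power at $yz$, and then the inequality $qy^{q-1}(1-y)\le1-y^q$ for $y$ and for $z$. This gives
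\[ U(t+a+b)\ge(yz)^q-q(yz)^{q-1}(1-y)(1-z)\ge(yz)^q-\tfrac1q(1-y^q)(1-z^q). \]
Adding $1-y^q-z^q$ to both sides, we obtain~\eqref{four}.
\smallskip

Step 2. Fix $\tau>0$ and define $\Phi$ by $\Phi\big(\frac{|x|^2}{4\tau}\big):=\big(e^{\tau\Delta}U(|\cdot|^2)\big)(x)$. We claim that $\Phi^{1/q}$ is convex. Expanding the spherical mean of $e^{x\cdot y/(2\tau)}$ in a power series, one has the classical representation of the noncentral chi-squared law as a Poisson mixture:
\[
\Phi(\theta)=\sum_{j\ge0}\pi_j(\theta)\,a_j,\qquad\pi_j(\theta):=e^{-\theta}\frac{\theta^j}{j!},\qquad a_j:=\mathbb E\,U(X_j),
\]
where $X_j$ is a Gamma random variable with shape $\frac n2+j$ and scale $4\tau$. Therefore,
\[
\Phi'=\sum_{j\ge0}\pi_j\,(a_{j+1}-a_j)\qquad\mbox{and}\qquad\Phi''=\sum_{j\ge0}\pi_j\,(a_j-2a_{j+1}+a_{j+2}).
\]
Let $RU(t):=\mathbb E\,U(t+E)$, where $E$ is exponential with mean $4\tau$. Averaging~\eqref{four} over independent copies $a$, $b$ of $E$, we get
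\[ (U-RU)^2\le c\,U\,(U-2RU+R^2U). \]
Adding an independent copy of $E$ to $X_j$ gives the law of $X_{j+1}$, so $\mathbb E\,R^kU(X_j)=a_{j+k}$. The Cauchy--Schwarz inequality thus yields
\[ (a_j-a_{j+1})^2\le c\,a_j\,(a_j-2a_{j+1}+a_{j+2}). \]
A second application of it gives $(\Phi')^2\le c\,\Phi\,\Phi''$, that is, $(\Phi^{1/q})''\ge0$.
\smallskip

Step 3. By Theorem~\ref{th:ker}(a) and Step~2, $F^{1/q}$ is the $L^q$ norm, with respect to a measure in $\tau$, of a family of nonnegative convex functions. It is therefore convex, by Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
Let $U(t):=u(\sqrt t)$ and suppose that $U^{1/q}$ is convex for some $q\ge1$. Then Lemma~\ref{lem:power} applies to $U^p$ with exponent $pq$, and~\eqref{inteq} shows that $U^{1/(pq)}$ is convex. Starting from Lemma~\ref{lem:conv}, we find that $p^j(U^{1/p^j}-1)$ is convex for every $j$. The limit as $j\to+\infty$ is $\log U$.
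\end{proof}

\section{The dilation identity}\label{sec:dil}

We now study the function $x\cdot\nabla u$. To this end, we set
\[
\gamma:=-\frac{x\cdot\nabla u}{u}\ge0,\qquad\beta:=\frac n{p+1},\qquad
\kappa:=\frac{\int_{\R^n}f\,(\M*u)\,dx}{\int_{\R^n}fu\,dx}>0.
\]
An integration by parts gives, for $q\ge1$ and $r>0$,
\begin{equation}\label{parts}
\int_{B_r}u^q\gamma\,dx=\frac nq\int_{B_r}\big(u^q-u^q(r)\big)\,dx,
\qquad\mbox{and so}\qquad\int_{\R^n}u^q\gamma\,dx=\frac nq\int_{\R^n}u^q\,dx.
\end{equation}

\subsection{The equation for the dilation and the range of exponents}

\begin{Lemma}\label{lem:dil}
We have that $f\gamma^2\in L^1(\R^n)$ and
\begin{equation}\label{dil}
u\gamma-p\,\K*(f\gamma)+(p-1)\beta u=\omega,\qquad\mbox{where }\ \omega:=2(\M*u-\kappa u).
\end{equation}
Moreover, \eqref{sub} holds true.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:log}, $\gamma(r)/r^2$ is nonincreasing. Hence $r^n\gamma(r)\le(n+2)\int_0^r\gamma(\rho)\rho^{n-1}d\rho$. Tonelli's Theorem and~\eqref{parts} then give
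\[
\int_0^{+\infty}f\gamma^2r^{n-1}dr=\frac1p\int_0^{+\infty}(-f')\,r^n\gamma\,dr\le\frac{n+2}p\int_0^{+\infty}f\gamma\rho^{n-1}d\rho<+\infty.
\]

By~\eqref{parts}, the functions $x\cdot\nabla u=-u\gamma$ and $x\cdot\nabla f=-pf\gamma$ are integrable. We have $\widehat u=\widehat\K\widehat f$, and $\widehat\K$ is smooth in $\R^n\setminus\{0\}$, with $\xi\cdot\nabla\widehat\K=-2(s_\star-\widehat\M)\widehat\K$. Thus, in the sense of distributions in $\R^n\setminus\{0\}$,
\[
\widehat{x\cdot\nabla u}=-(n+\xi\cdot\nabla)\widehat u=\widehat\K\;\widehat{x\cdot\nabla f}+2(s_\star-\widehat\M)\,\widehat u.
\]
The first and last members are continuous, so they agree everywhere. That is,
\begin{equation}\label{dil0}
u\gamma-p\,\K*(f\gamma)=2(\M*u-s_\star u).
\end{equation}
We multiply by $f$ and integrate. Using $\K*f=u$ and~\eqref{parts} with $q=p+1$, we obtain the Pohozaev identity
\[ (p-1)\beta=2(s_\star-\kappa). \]
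This and~\eqref{dil0} give~\eqref{dil}. Since $\kappa>0$, we also get $n(p-1)<2s_\star(p+1)$, which is~\eqref{sub}.
\end{proof}

\subsection{Comparison with tangent Gaussians}
The next estimate controls the right-hand side of~\eqref{dil}.

\begin{Lemma}\label{lem:gauss}
For $R>0$, let
\[ \kappa(R):=\frac{\int_{B_R}f\,(\M*u)\,dx}{\int_{B_R}fu\,dx}. \]

Then,
\begin{equation}\label{gauss}
(\M*u)(R)>\kappa(R)\,u(R)\qquad\mbox{and}\qquad\kappa(R)<\kappa.
\end{equation}
\end{Lemma}

\begin{proof}
Consider a supporting line at $t=R^2$ of the convex, strictly decreasing function $\log u(\sqrt t)$. It gives a Gaussian $G(x)=Ce^{-b|x|^2}$, with $b>0$, such that
\[ G\le u\ \mbox{ in }\R^n,\qquad G(R)=u(R),\qquad\frac uG\ \mbox{ is nonincreasing on }[0,R]. \]
We define
\[ \psi:=\frac uG\,\chi_{B_R}+\chi_{\R^n\setminus B_R},\qquad\varphi:=\frac fG\,\chi_{B_R},\qquad E:=(u-G)\,\chi_{\R^n\setminus B_R}\ge0, \]
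so that $u=\psi G+E\ge G+E$. Both $\psi$ and $\varphi=u^{p-1}\psi\chi_{B_R}$ are bounded, radial and nonincreasing. Hence
\begin{align*}
&\int_{B_R}f\,\M*(\psi G)\,dx-\int_{B_R}fu\,\frac{\M*G}G\,dx\\
&\qquad=\frac12\iint_{\R^{2n}}\M(x-y)G(x)G(y)\big(\varphi(x)-\varphi(y)\big)\big(\psi(y)-\psi(x)\big)\,dx\,dy\le0.
\end{align*}
In addition, the radial function
\[ \frac{(\M*G)(x)}{G(x)}=\int_{\R^n}\M(y)\,e^{-b|y|^2}\cosh(2b\,x\cdot y)\,dy \]
is strictly increasing. As a result,
\begin{equation}\label{g1}
\int_{B_R}f\,\M*(\psi G)\,dx<\frac{(\M*G)(R)}{u(R)}\int_{B_R}fu\,dx.
\end{equation}

On the other hand, $\M*E$ is continuous, and it is nondecreasing on $[0,R]$ by Theorem~\ref{th:ker}(b). Since $u\ge u(R)$ in $B_R$,
\begin{equation}\label{g2}
\int_{B_R}f\,(\M*E)\,dx\le\frac{(\M*E)(R)}{u(R)}\int_{B_R}fu\,dx.
\end{equation}
Adding~\eqref{g1} and~\eqref{g2}, and recalling that $G+E\le u$, we get the first inequality in~\eqref{gauss}. That inequality says that $\kappa'(R)>0$. Since $\kappa(R)\to\kappa$ as $R\to+\infty$, the second one follows.
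\end{proof}

\section{Nondegeneracy of positive solutions}\label{sec:nondeg}

In this section we prove part~(c) of Theorem~\ref{th:gen}. Let
\[ \HH:=L^2(\R^n,u^{p-1}dx)\qquad\mbox{and}\qquad Pv:=\K*(u^{p-1}v). \]
With $a:=u^{(p-1)/2}$, the operator $P$ on $\HH$ is unitarily equivalent to $g\mapsto a\,\K*(ag)$ on $L^2(\R^n)$. So it is compact, self-adjoint and positive semidefinite. By Lemma~\ref{lem:int},
\[ Pu=u\qquad\mbox{and}\qquad P\,\partial_iu=\frac1p\,\partial_iu. \]
The main result of the section is that the rest of the spectrum lies below $1/p$.

\begin{Proposition}\label{prop:gap}
The restriction of $P$ to the orthogonal complement of $\{u,\partial_1u,\dots,\partial_nu\}$ in $\HH$ has norm strictly less than $1/p$.
\end{Proposition}

\subsection{Conjugation with a Hardy operator}
Let $m(r):=\int_{B_r}f\,dx$. We work in the space $L^2(dm)$ on $(0,+\infty)$, that is, the space of radial functions in $L^2(\R^n,f\,dx)$. Its scalar product is denoted by $(\cdot,\cdot)$, and integrals without limits are over $(0,+\infty)$. We define
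\[ Ah(r):=\frac1{m(r)}\int_0^rh\,dm\qquad\mbox{and}\qquad Dh:=h-Ah. \]
Notice that $Dh(r)$ depends only on the values of $h$ in $(0,r]$, and that $Dh(r)\ge0$ if $h$ is nondecreasing there.

In the variable $m$, the map $A$ is the classical Hardy operator, so it is bounded on $L^2(dm)$. We also recall the identity (compare~\cite{BHS})
\begin{equation}\label{iso}
D^*D\mbox{ is the orthogonal projection onto }\Big\{h:\int h\,dm=0\Big\}.
\end{equation}
Indeed, $(2h-Ah)Ah\,dm=d\big(m\,(Ah)^2\big)$. For bounded $h$, and then for all $h$ by density, this gives $(Dh,Dh)=(h,h)-(h,1)^2/(1,1)$.

We consider the bounded, self-adjoint operators on $L^2(dm)$ given by
\[ Sh:=uh-\K*(fh)\qquad\mbox{and}\qquad Vh:=uh-\frac{(h,u)}{(1,u)}\,u. \]
Both annihilate the constants. By Lemma~\ref{lem:dil} and~\eqref{parts}, we have $\gamma\in L^2(dm)$ and
\begin{equation}\label{dil2}
V\gamma=u(\gamma-\beta),\qquad pS\gamma-(p-1)V\gamma=\omega.
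\end{equation}

\begin{Lemma}\label{lem:sign}
There exist bounded integral operators $N_1$ and $N_2$ on $L^2(dm)$, with symmetric and nonnegative kernels, such that, for all $h\in L^2(dm)$,
\[ DSh=u\,Dh-N_1Dh\qquad\mbox{and}\qquad DVh=u\,Dh+N_2Dh. \]
\end{Lemma}

\begin{proof}
By~\eqref{iso}, $DS=(DSD^*)D$ and $DV=(DVD^*)D$. Thus we set
\[ N_1:=u-DSD^*\qquad\mbox{and}\qquad N_2:=DVD^*-u, \]
where $u$ stands for the multiplication operator. We compute their kernels with respect to $dm$. After expanding $D=I-A$, each term below is a composition of bounded operators with nonnegative kernels, so Tonelli's Theorem applies. By symmetry, it suffices to consider points $(r,\rho)$ with $r<\rho$.

The kernel of $A$ is $\chi_{\{\rho<r\}}/m(r)$. Hence $D\circ u\circ D^*-u=-A\circ u-u\circ A^*+A\circ u\circ A^*$ has kernel
\[ b(r,\rho)=\frac{Au(r)-u(r)}{m(\rho)}=\frac{|Du(r)|}{m(\rho)}\qquad\mbox{for }r<\rho. \]
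Here we used that $Du\le0$. The kernel of $N_2$ is therefore
\[ b(r,\rho)-\frac{Du(r)\,Du(\rho)}{(1,u)}=b(r,\rho)\left(1-\frac{m(\rho)\,|Du(\rho)|}{(1,u)}\right). \]
This is nonnegative, because $m(\rho)|Du(\rho)|\le\int_0^\rho u\,dm\le(1,u)$.

Next, let $k(r,\rho)$ be the mean of $\K(x-\cdot)$ over $\partial B_\rho$, where $|x|=r$. This is the kernel of the operator $Kh:=\K*(fh)$, and $\int k(r,\rho)\,dm(\rho)=u(r)$ by~\eqref{inteq}. The kernel of $DKD^*$ is obtained by applying $D$ to $k$ in each variable. Applying it in the second variable, we get
\[
\Psi_\rho(r)-\frac{u(r)}{m(\rho)},\qquad\mbox{where}\quad
\Psi_\rho(r):=k(r,\rho)+\frac1{m(\rho)}\int_\rho^{+\infty}k(r,t)\,dm(t).
\]
So, for $r<\rho$, the kernel of $DKD^*$ is $D\Psi_\rho(r)+b(r,\rho)$, and that of $N_1$ is $D\Psi_\rho(r)$. By Theorem~\ref{th:ker}(b), $\Psi_\rho$ is nondecreasing on $(0,\rho)$. Hence $D\Psi_\rho(r)\ge0$, as desired.
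\end{proof}

\subsection{The spectral gap for radial functions}
We will use Schur's test in the following form. Let $N$ be a bounded operator on $L^2(dm)$ with a symmetric, nonnegative kernel, and let $\eta$ be measurable, positive and finite a.e. Then
\begin{equation}\label{schur}
(\zeta,N\zeta)\le\int\frac{N\eta}\eta\,\zeta^2\,dm\qquad\mbox{for all }\zeta\in L^2(dm).
\end{equation}
This follows from $2\zeta(r)\zeta(\rho)\le\zeta^2(r)\frac{\eta(\rho)}{\eta(r)}+\zeta^2(\rho)\frac{\eta(r)}{\eta(\rho)}$.

\begin{Lemma}\label{lem:hardy}
For all $\zeta\in L^2(dm)$, we have that $p\,(\zeta,N_1\zeta)\le(\zeta,u\zeta)$.
\end{Lemma}

\begin{proof}
Let
\[ \eta_0(r):=D\Big(\frac1f\Big)(r)=\frac1{f(r)\,m(r)}\int_{B_r}\big(f-f(r)\big)\,dx>0. \]
Since $1/f\notin L^2(dm)$, we use the truncations $h_R:=\min\{1/f,1/f(R)\}$. They are bounded and nondecreasing, so $Dh_R\ge0$, and $Dh_R=\eta_0$ on $(0,R)$. Moreover, $fh_R$ is nonincreasing. Hence so is $\K*(fh_R)$, and $D(\K*(fh_R))\le0$.

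By Lemma~\ref{lem:sign}, for a.e.\ $r<R$,
\begin{align*}
N_1(\eta_0\chi_{(0,R)})\le N_1Dh_R&=u\,Dh_R-D(uh_R)+D\big(\K*(fh_R)\big)\\
&\le A(uh_R)-u\,Ah_R=\frac1{m(r)}\int_{B_r}\big(u-u(r)\big)\,dx.
\end{align*}
By convexity, $f-f(r)\ge p\,u^{p-1}(r)\,(u-u(r))$, so the last expression is at most $u(r)\eta_0(r)/p$. Letting $R\to+\infty$, we get $pN_1\eta_0\le u\eta_0$ by monotone convergence. The claim now follows from~\eqref{schur}.
\end{proof}

\begin{Lemma}\label{lem:eta}
Let $\eta:=D\gamma\in L^2(dm)$.

Then, a.e.\ in $(0,+\infty)$, we have that $\eta>0$ and
\begin{equation}\label{super}
u\eta-pN_1\eta-(p-1)N_2\eta=D\omega>0.
\end{equation}
\end{Lemma}

\begin{proof}
The equality in~\eqref{super} follows from~\eqref{dil2} and Lemma~\ref{lem:sign}. Since $A(\M*u)(r)=\kappa(r)Au(r)$, Lemma~\ref{lem:gauss} gives, at every $r>0$,
\[
\tfrac12D\omega=\M*u-\kappa u+\big(\kappa-\kappa(r)\big)Au>\big(\kappa-\kappa(r)\big)(Au-u)\ge0.
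\]
This proves~\eqref{super}.

The key observation is now that $N_2\eta$ can be computed without knowing the sign of $\eta$. Let $\vartheta(r):=|B_r|f(r)/m(r)\in(0,1)$. By~\eqref{parts} with $q=p$ and $q=p+1$,
\[ A\gamma=\frac np\,(1-\vartheta)\qquad\mbox{and}\qquad A\big(u(\gamma-\beta)\big)=-\beta u\vartheta. \]
Consequently,
\[
N_2\eta=DV\gamma-u\eta=u\big(\gamma-\beta(1-\vartheta)\big)-u\Big(\gamma-\frac np(1-\vartheta)\Big)=\frac{n\,u\,(1-\vartheta)}{p(p+1)}>0.
\]
From this and~\eqref{super}, the function $F:=u\eta-pN_1\eta$ is positive a.e. We test it against $\eta^-:=\max\{-\eta,0\}$. By Lemmata~\ref{lem:sign} and~\ref{lem:hardy},
\[ (F,\eta^-)=-\big[(\eta^-,u\eta^-)-p(\eta^-,N_1\eta^-)\big]-p\,(\eta^-,N_1\eta^+)\le0. \]
Hence $\eta^-=0$, and then $u\eta=F+pN_1\eta>0$ a.e.
\end{proof}

\begin{Lemma}\label{lem:rad}
Let $v\in\HH\setminus\{0\}$ be radial, with $\langle v,u\rangle_\HH=0$.

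Then, $p\,\langle v,Pv\rangle_\HH<\|v\|_\HH^2$.
\end{Lemma}

\begin{proof}
Consider the continuous quadratic form on $\HH$ given by
\[ \mathscr Q(w):=\|w\|_\HH^2-p\,\langle w,Pw\rangle_\HH+(p-1)\frac{\langle w,u\rangle_\HH^2}{\|u\|_\HH^2}. \]
If $h\in L^2(dm)$, then $\mathscr Q(uh)=(h,pSh-(p-1)Vh)$. Set $N:=pN_1+(p-1)N_2$. Since $Sh$ and $Vh$ are orthogonal to the constants, \eqref{iso} and Lemma~\ref{lem:sign} give
\[ \mathscr Q(uh)=(Dh,u\,Dh)-(Dh,N\,Dh). \]
By Lemma~\ref{lem:eta}, we can use~\eqref{schur} with $\eta=D\gamma$, and $N\eta=u\eta-D\omega$. Thus,
\begin{equation}\label{coer}
\mathscr Q(uh)\ge\int\frac{D\omega}{D\gamma}\,(Dh)^2\,dm.
\end{equation}

Now let $h:=v/u$. For each $R>0$, the function $h\chi_{(0,R)}$ is in $L^2(dm)$, and $D(h\chi_{(0,R)})=Dh$ on $(0,R)$. Also, $v\chi_{B_R}\to v$ in $\HH$ as $R\to+\infty$. So~\eqref{coer} holds for this $h$ too.

If $Dh=0$ a.e., then $(Ah)'=\frac{m'}mDh=0$, so $h=Ah$ is constant. This is excluded by the assumptions on $v$. Hence $\mathscr Q(v)>0$, as claimed.
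\end{proof}

\subsection{Kernel and Morse index of the linearized operator}
Nonradial functions are handled by a standard argument (compare~\cite{FLS,FW}).

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Suppose that the claim is false. By compactness, there is $v\ne0$, orthogonal to $u,\partial_1u,\dots,\partial_nu$, such that $Pv=\theta v$ with $\theta\ge1/p$.

Fix a unit vector $e$ and let $\bar x$ be the reflection of $x$ across $e^\perp$. The functions that are odd under this reflection form an invariant subspace for $P$. We identify it with $L^2(\{x\cdot e>0\},u^{p-1}dx)$, where $P$ has the positive kernel $\K(x-y)-\K(\bar x-y)$. There, $-\partial_eu$ is a nonnegative eigenfunction. By the Perron--Frobenius Theorem, $1/p$ is the largest eigenvalue on this subspace, and it is simple.

The odd part of $v$ is thus a multiple of $\partial_eu$, and it vanishes by orthogonality. Since $e$ is arbitrary, $v$ is radial. This contradicts Lemma~\ref{lem:rad}.
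\end{proof}

\begin{Corollary}\label{cor:nondeg}
Let $L:=\mathcal L_\mu+1-pu^{p-1}$, with domain $\{v\in L^2(\R^n):\phi(|\xi|^2)\widehat v\in L^2(\R^n)\}$.

Then, $L$ has Morse index one and $\ker L=\operatorname{span}\{\partial_1u,\dots,\partial_nu\}$.
\end{Corollary}

\begin{proof}
A function $v\in L^2(\R^n)\subset\HH$ lies in $\ker L$ if and only if $Pv=v/p$. So the description of the kernel follows from Proposition~\ref{prop:gap}.

Since $\langle Lu,u\rangle_{L^2}=-(p-1)\int_{\R^n}u^{p+1}dx<0$, the Morse index is at least one. Let now $v$ be in the domain of $L$, with $\langle v,u\rangle_\HH=0$, and set $\mathscr E(v):=\langle\mathcal L_\mu v+v,v\rangle_{L^2}$. By the Cauchy--Schwarz inequality in Fourier variables and Proposition~\ref{prop:gap},
\[ \|v\|_\HH^4=\langle v,u^{p-1}v\rangle_{L^2}^2\le\mathscr E(v)\,\langle v,Pv\rangle_\HH\le\frac1p\,\mathscr E(v)\,\|v\|_\HH^2. \]
Thus $\langle Lv,v\rangle_{L^2}\ge0$ on a subspace of codimension one.
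\end{proof}

\section{Existence and uniqueness of positive solutions}\label{sec:uniq}

In this section we complete the proofs of the results stated in the introduction.

\subsection{A normalized iteration}
In this part we assume~\eqref{sub}, that is, $\frac{p-1}{p+1}<\frac{2s_\star}n$. We fix $\delta$ with
\[ \frac{p-1}{p+1}<\delta<\min\Big\{\frac{2s_\star}n,\frac p{p+1}\Big\}. \]
By Theorem~\ref{th:ker}(c) and Young's inequality, for $a$, $b\in[1,+\infty]$,
\begin{equation}\label{young}
\|\K*g\|_b\le C\|g\|_a\qquad\mbox{whenever }\ 0\le\frac1a-\frac1b\le\delta.
\end{equation}

\begin{Lemma}\label{lem:boot}
Let $u\in L^{p+1}(\R^n)$ be nontrivial and nonnegative, with $u=\K*u^p$.

Then, $u$ is a positive solution of~\eqref{gen}.
\end{Lemma}

\begin{proof}
Suppose that $u\in L^a(\R^n)$ with $a\ge p+1$. By~\eqref{young}, $u\in L^b(\R^n)$ with $\frac1b=\max\{0,\frac pa-\delta\}$. Since $\frac pa-\delta\le\frac1a-\big(\delta-\frac{p-1}{p+1}\big)$, finitely many steps give $u\in L^\infty(\R^n)$. Then $u=\K*u^p$ is positive and uniformly continuous. Being in $L^{p+1}(\R^n)$, it vanishes at infinity, and Lemma~\ref{lem:int} applies.
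\end{proof}

In particular, every nontrivial, nonnegative weak solution of~\eqref{gen} with $\int_{\R^n}\phi(|\xi|^2)|\widehat u|^2d\xi<+\infty$ is a positive solution. Indeed, it lies in $L^{p+1}(\R^n)$ by~\eqref{lower} and the Sobolev embedding, and the Fourier transform of the equation gives $u=\K*u^p$.
\medskip

Let $X$ be the set of nonnegative, radial, nonincreasing functions $w$ with $\|w\|_{p+1}=1$. It is closed in $L^{p+1}(\R^n)$. It is also connected, since any two of its points are joined by their normalized convex combinations. For $w\in X$, we set
\[ \Lambda(w):=\|\K*w^p\|_{p+1},\qquad Tw:=\frac{\K*w^p}{\Lambda(w)},\qquad J(w):=\int_{\R^n}w^p\,(\K*w^p)\,dx. \]
By~\eqref{young}, the maps $T:X\to X$ and $\Lambda$, $J:X\to(0,+\infty)$ are continuous. By Lemmata~\ref{lem:int} and~\ref{lem:boot}, the formulas
\begin{equation}\label{bij}
u=\Lambda(w)^{-\frac1{p-1}}\,w,\qquad w=\frac u{\|u\|_{p+1}}
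\end{equation}
give a bijection between the fixed points of $T$ and the radial, decreasing positive solutions of~\eqref{gen}. The map $T$ is a variant of Petviashvili's iteration. The link between its local convergence and the spectrum of the linearized operator is well known, see~\cite{PS}.

\begin{Lemma}\label{lem:orbit}
For every $w\in X$, a subsequence of $T^jw$ converges to a fixed point of $T$.
\end{Lemma}

\begin{proof}
By the H\"older inequality, and by the Cauchy--Schwarz inequality for the positive definite kernel $\K$,
\[ J(w)\le\Lambda(w)=\int_{\R^n}(Tw)^p\,(\K*w^p)\,dx\le\sqrt{J(Tw)\,J(w)}. \]
Hence $J(Tw)\ge J(w)$. If equality holds, then it holds in the H\"older inequality too, and so $Tw=w$.

Let $\frac1b:=\frac p{p+1}-\delta$, so that $p+1<b<+\infty$. We have $\Lambda(T^jw)\ge J(T^jw)\ge J(w)>0$. Thus, by~\eqref{young}, the sequence $(T^jw)_{j\ge1}$ is bounded in $L^{(p+1)/p}(\R^n)$ and in $L^b(\R^n)$. Since its terms are radial and nonincreasing,
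\[ T^jw(x)\le C\min\Big\{|x|^{-\frac nb},\,|x|^{-\frac{np}{p+1}}\Big\}, \]
and the right-hand side is in $L^{p+1}(\R^n)$. By Helly's Theorem and dominated convergence, a subsequence converges to some $\bar w\in X$. Since $J(T^jw)$ is monotone, $J(T\bar w)=J(\bar w)$, and therefore $T\bar w=\bar w$.
\end{proof}

\begin{Lemma}\label{lem:attract}
Let $w$ be a fixed point of $T$.

Then, $T^jz\to w$ for every $z$ in a neighborhood of $w$ in $X$.
\end{Lemma}

\begin{proof}
Let $Y$ be the space of radial functions in $L^{p+1}(\R^n)$. Replacing $z^p$ by $|z|^{p-1}z$, we extend $T$ to a $C^1$ map from a neighborhood of $w$ in $Y$ into $Y$. Let $u$ be given by~\eqref{bij}, and let $\HH$ and $P$ be as in Section~\ref{sec:nondeg}. Since $w^{p-1}/\Lambda(w)=u^{p-1}$, we find
\[ T'(w)v=p\left(Pv-\frac{\langle Pv,u\rangle_\HH}{\|u\|_\HH^2}\,u\right). \]
By Proposition~\ref{prop:gap}, this operator has norm $\theta<1$ on the radial functions of $\HH$.

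The H\"older inequality gives $\|v\|_\HH\le C\|v\|_{p+1}$ and $\|u^{p-1}v\|_{(p+1)/p}\le C\|v\|_\HH$. By the latter and~\eqref{young}, $T'(w)$ is bounded from $\HH$ to $L^{p+1}(\R^n)$. So the norm of $T'(w)^k$ on $Y$ is at most $C\theta^{k-1}$.

We fix $k$ such that this is less than $\frac12$. Then $\|T^kz-w\|_{p+1}\le\frac12\|z-w\|_{p+1}$ for $z$ close to $w$. Hence $T^{kj}z\to w$ as $j\to+\infty$, and the claim follows from the continuity of $T$.
\end{proof}

\begin{Proposition}\label{prop:unique}
The map $T$ has exactly one fixed point in $X$.
\end{Proposition}

\begin{proof}
For each fixed point $w$, let $X_w:=\{z\in X:T^jz\to w\}$. These sets are nonempty and pairwise disjoint. They are open in $X$, by Lemma~\ref{lem:attract} and the continuity of $T$. By Lemmata~\ref{lem:orbit} and~\ref{lem:attract}, they cover $X$. Since $X$ is nonempty and connected, there is exactly one of them.
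\end{proof}

\subsection{Classification and sharp decay at infinity}

\begin{proof}[Proof of Theorem~\ref{th:gen}]
By Proposition~\ref{prop:sym}, every positive solution is a translate of a radial, strictly decreasing one. If there is such a solution, \eqref{sub} holds by Lemma~\ref{lem:dil}. Conversely, under~\eqref{sub} there is exactly one, by Proposition~\ref{prop:unique} and~\eqref{bij}. This gives the first claim and~(a). Part~(b) follows from Lemma~\ref{lem:int} and Propositions~\ref{prop:sym} and~\ref{prop:log}, and part~(c) is Corollary~\ref{cor:nondeg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:frac}]
We apply Theorem~\ref{th:gen} with $\mu=\delta_s$. The positive solution lies in $H^1(\R^n)$, so it is a weak solution in $H^s(\R^n)$. Conversely, nontrivial, nonnegative weak solutions are positive solutions, as observed after Lemma~\ref{lem:boot}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:nondeg}]
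We apply Theorem~\ref{th:gen} with $\mu=\delta_1+\delta_s$, for which $s_\star=1$. It remains to check that the radial solution $Q$ is classical and satisfies~\eqref{tail}.

By Theorem~\ref{th:ker}(d), $\nabla\K\in L^1(\R^n)$. Hence $\nabla Q=\nabla\K*Q^p$ is bounded and continuous, and then so is $\partial_i\partial_jQ=\partial_i\K*\partial_j(Q^p)$. Thus $Q$ is a classical solution.

Splitting the integral in~\eqref{inteq} at $|y|=|x|/2$, we see that
\begin{equation}\label{split}
0\le Q(x)-\int_{B_{|x|/2}}\K(x-y)\,Q^p(y)\,dy\le Q^p(x/2).
\end{equation}
For $|x|\ge1$ and $y\in B_{|x|/2}$, Theorem~\ref{th:ker}(a),(d) gives $\K(x-y)\le C|x|^{-n-2s}$. So, if $Q=O(|x|^{-a})$ at infinity, then $Q=O(|x|^{-\min\{n+2s,\,pa\}})$. We can start from $a=n$, because $Q$ is integrable and radially decreasing. After finitely many steps we get $Q=O(|x|^{-n-2s})$, and therefore $Q^p(x/2)=o(|x|^{-n-2s})$.

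We now multiply~\eqref{split} by $|x|^{n+2s}$. Dominated convergence and Theorem~\ref{th:ker}(d) give~\eqref{tail}.
\end{proof}

\appendix

\section{Properties of the Bessel kernel}\label{app}

Here we prove Theorem~\ref{th:ker}. For $n=1$ and $\mu=\delta_1+\delta_s$, the representation of $\K$ below and the limit in~(d) can be found in~\cite[Section~2]{SZZ2}.

\subsection{Stieltjes representations}
For $\tau>0$, let
\[ Y_\tau(x):=\tau\int_0^{+\infty}e^{-\tau t}\,(4\pi t)^{-\frac n2}e^{-\frac{|x|^2}{4t}}\,dt. \]
Then $\|Y_\tau\|_1=1$ and $\widehat Y_\tau(\xi)=\frac\tau{\tau+|\xi|^2}$. Also, $Y_\tau(x)=\tau^{n/2}Y_1(\sqrt\tau x)$, and $\Delta Y_\tau=\tau Y_\tau>0$ away from the origin.

We recall the characterization of Stieltjes functions, see~\cite[Corollary~7.4]{SSV}. Let $g$ be holomorphic in $\C\setminus(-\infty,0]$ and positive on $(0,+\infty)$, with a limit at $0^+$, and suppose that $\operatorname{Im}g\le0$ in the upper half-plane. Then
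\[ g(z)=\frac az+b+\int_{(0,+\infty)}\frac\tau{z+\tau}\,d\varrho(\tau) \]
for some $a$, $b\ge0$ and some nonnegative measure $\varrho$. If $g(0^+)$ is finite and $g(+\infty)=0$, then $a=b=0$ and $\varrho$ has mass $g(0^+)$.

\begin{Lemma}\label{lem:stieltjes}
There exist nonnegative measures $\varrho_\K$ and $\varrho_\M$ on $(0,+\infty)$, of masses $1$ and $s_\star$, such that, for $z\in\C\setminus(-\infty,0]$,
\[
\frac1{\phi(z)}=\int\frac\tau{z+\tau}\,d\varrho_\K(\tau)\qquad\mbox{and}\qquad
s_\star-\frac{z\phi'(z)}{\phi(z)}=\int\frac\tau{z+\tau}\,d\varrho_\M(\tau).
\]
\end{Lemma}

\begin{proof}
Let $\nu:=\delta_0+\mu$, so that $\phi(z)=\int z^\sigma d\nu(\sigma)$. This function is holomorphic in $\C\setminus(-\infty,0]$. For $z=|z|e^{i\theta}$ with $\theta\in(0,\pi)$, we have $\operatorname{Im}\phi(z)>0$. In particular, $\phi$ has no zeros in the slit plane. Moreover, by symmetrization,
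\[
\operatorname{Im}\big(z\phi'(z)\,\overline{\phi(z)}\big)=\frac12\iint(\sigma-\sigma')\sin\big((\sigma-\sigma')\theta\big)\,|z|^{\sigma+\sigma'}\,d\nu(\sigma)\,d\nu(\sigma')\ge0,
\]
because $|\sigma-\sigma'|\le1$. Hence both functions in the statement have nonpositive imaginary part in the upper half-plane.

They are positive on $(0,+\infty)$, with limits $1$ and $s_\star$ at $0^+$. They tend to zero at $+\infty$ by~\eqref{lower}. For the second function, this uses that, for $t\ge1$ and $\epsilon\in(0,s_\star)$,
\[ s_\star-\frac{t\phi'(t)}{\phi(t)}=\frac1{\phi(t)}\int(s_\star-\sigma)\,t^\sigma\,d\nu(\sigma)\le\epsilon+\frac{C\,t^{s_\star-\epsilon}}{\phi(t)}. \]
The characterization recalled above now gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{th:ker}}
We define
\[ \K:=\int Y_\tau\,d\varrho_\K(\tau)\qquad\mbox{and}\qquad\M:=\int Y_\tau\,d\varrho_\M(\tau). \]
By Lemma~\ref{lem:stieltjes}, these functions are integrable, have the required Fourier transforms and satisfy~(a).

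The mean of $Y_\tau(x-\cdot)$ over $\partial B_\rho$ is a radial, subharmonic function of $x\in B_\rho$. It is therefore nondecreasing in $|x|$. Integrating in $\tau$, we obtain~(b).

To prove~(c), we choose $\sigma<s_\star$ with $n(1-\frac1q)<2\sigma<n$. By monotonicity and~\eqref{lower},
\[ r^n\K(r)\le C\int_{\R^n}\K(x)\,e^{-|x|^2/r^2}dx=C'\int_{\R^n}\widehat\K(\xi/r)\,e^{-|\xi|^2/4}\,d\xi\le C''r^{2\sigma}. \]
Since $(n-2\sigma)q<n$, this shows that $\K\in L^q(B_1)$. Outside $B_1$, the kernel is bounded and integrable, and~(c) follows.

Finally, let $\phi(z)=1+z+z^s$. Then $1/\phi$ extends continuously to the closed upper half-plane, and the Stieltjes inversion formula gives
\[ d\varrho_\K(\tau)=\frac{\sin(\pi s)}\pi\,\tau^{s-1}\,\Theta(\tau)\,d\tau,\qquad\Theta(\tau):=\big|1-\tau+\tau^se^{i\pi s}\big|^{-2}. \]
The function $\Theta$ is continuous on $[0,+\infty)$, with $\Theta(0)=1$ and $\Theta(\tau)=O(\tau^{-2})$ at infinity. Since $\|\nabla Y_\tau\|_1=C\sqrt\tau$, we deduce that $\K\in W^{1,1}(\R^n)$. Furthermore, by scaling,
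\[ |x|^{n+2s}\K(x)=\frac{\sin(\pi s)}\pi\int_0^{+\infty}Y_\tau(e_1)\,\tau^{s-1}\,\Theta\Big(\frac\tau{|x|^2}\Big)\,d\tau. \]
By dominated convergence, as $|x|\to+\infty$ this tends to
\[
\frac{\sin(\pi s)}\pi\,\Gamma(1+s)\int_0^{+\infty}(4\pi t)^{-\frac n2}e^{-\frac1{4t}}\,\frac{dt}{t^{1+s}}
=\frac s{\Gamma(1-s)}\cdot\frac{4^s\,\Gamma(\frac n2+s)}{\pi^{n/2}}=c_{n,s}.
\]
This proves~(d) and completes the proof of Theorem~\ref{th:ker}.\qed

\begin{thebibliography}{99}

\bibitem{AT} C.~J. Amick and J.~F. Toland, \emph{Uniqueness and related analytic properties for the Benjamin--Ono equation---a nonlinear Neumann problem in the plane}, Acta Math. 167 (1991), 107--126.

\bibitem{BHS} A. Brown, P.~R. Halmos and A.~L. Shields, \emph{Ces\`aro operators}, Acta Sci. Math. (Szeged) 26 (1965), 125--137.

\bibitem{CW} R. Chen and J. Wang, \emph{Uniqueness and nondegeneracy of positive solutions for a quadratic Schr\"odinger system}, arXiv:2612.05010.

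\bibitem{CLO} W. Chen, C. Li and B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006), 330--343.

\bibitem{DSVZ} S. Dipierro, X. Su, E. Valdinoci and J. Zhang, \emph{Qualitative properties of positive solutions of a mixed order nonlinear Schr\"odinger equation}, Discrete Contin. Dyn. Syst. 45 (2025), 1948--2000; arXiv:2411.09941.

\bibitem{FV} M.~M. Fall and E. Valdinoci, \emph{Uniqueness and nondegeneracy of positive solutions of $(-\Delta)^su+u=u^p$ in $\R^N$ when $s$ is close to $1$}, Comm. Math. Phys. 329 (2014), 383--404.

\bibitem{FW} M.~M. Fall and T. Weth, \emph{Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire, doi:10.4171/aihpc/172.

\bibitem{FQT} P. Felmer, A. Quaas and J. Tan, \emph{Positive solutions of the nonlinear Schr\"odinger equation with the fractional Laplacian}, Proc. Roy. Soc. Edinburgh Sect. A 142 (2012), 1237--1262.

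\bibitem{Fr} R.~L. Frank, \emph{On the uniqueness of ground states of non-local equations}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (2011).

\bibitem{FL} R.~L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013), 261--318.

\bibitem{FLS} R.~L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.

\bibitem{Gou} T. Gou, \emph{Non-degeneracy and uniqueness of ground states to nonlinear elliptic equations with mixed local and nonlocal operators}, arXiv:2509.25677.

\bibitem{JZZ} Y. Jiang, X. Zeng and H.~S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.

\bibitem{Kw} M.~K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.

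\bibitem{PS} D.~E. Pelinovsky and Y.~A. Stepanyants, \emph{Convergence of Petviashvili's iteration method for numerical approximation of stationary solutions of nonlinear wave equations}, SIAM J. Numer. Anal. 42 (2004), 1110--1127.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics. IV. Analysis of operators}, Academic Press, 1978.

\bibitem{SSV} R.~L. Schilling, R. Song and Z. Vondra\v{c}ek, \emph{Bernstein functions. Theory and applications}, 2nd ed., De Gruyter, 2012.

\bibitem{SW} E.~M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\bibitem{SZZ1} X. Su, C. Zhang and J. Zhang, \emph{Uniqueness and nondegeneracy of ground states of $-\Delta u+(-\Delta)^su+u=u^{p+1}$ in $\R^n$ when $s$ is close to $0$ and $1$}, arXiv:2410.19616.

\bibitem{SZZ2} X. Su, C. Zhang and J. Zhang, \emph{Uniqueness of positive solutions of mixed Laplacian and fractional Laplacian in $\R$}, arXiv:2611.12035.

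\bibitem{XZZ} J. Xia, C. Zhang and X. Zhang, \emph{Positive solutions to the nonlinear Choquard equation: symmetry, uniqueness, and nondegeneracy}, arXiv:2611.05138.

\bibitem{LE} \emph{Nondegeneracy and uniqueness of positive finite-energy solutions of the Lane--Emden system with positive mass}, preprint, arXiv:2612.27695.

\bibitem{MD} \emph{Uniqueness, nondegeneracy and sharp radial coercivity for mixed-dispersion Schr\"odinger equations}, preprint, arXiv:2612.38499.

\end{thebibliography}

\end{document}
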